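\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\def\bbA{\mathbb{A}}\def\bbF{\mathbb{F}}\def\bbQ{\mathbb{Q}}\def\bbZ{\mathbb{Z}}
\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cK{\mathcal{K}}\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmrk}[defn]{Remark}
\newtheorem{exmp}[defn]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
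\numberwithin{equation}{section}

\title[Locality of $p$-adic completions over function fields]{Locality of $p$-adic completions of ordinary cusp forms on $\GL_n$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL_n$ over a function field of characteristic $p$, whose mod $p$ Satake parameter is ordinary at one place. We prove that at every place $x$, supersingular and supercuspidal places included, the completion of $\pi_x$ for the $p$-adic sup norm depends only on the unit-root characters of $\pi$ at $x$, and determines them. We characterize this completion in purely local terms, and we factor the integral structure of $\pi$ into local ones. There is no restriction on $n$ or $p$. For any split reductive group, we also prove that the local components of a mod $p$ automorphic representation all have their supersingular support on the same Levi subgroup.
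\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Locality over $p$-adic fields}
The $p$-adic Langlands program predicts that the Banach representations found in $p$-adic automorphic forms are governed by local parameters. The model case is $\GL_2(\bbQ_p)$, treated by Colmez \cite{Co10} and Emerton \cite{Em11}. For other groups the candidates are constructed globally, cf. \cite{CEG16}. A central question is whether they are \emph{local}, that is, whether they depend on nothing but the local parameter, cf. \cite{BHH26}. Breuil's lattice conjecture asks the same of the integral structure on a single type. Under genericity hypotheses it has been proved for tame types of $\GL_2$ and $\GL_3$ \cite{EGS15,LLLM20}; see also \cite{Ch25}.

Over a function field of characteristic $p$, the question arises at every place. The mod $p$ Satake parameters lie in a space stratified by the standard Levi subgroups, with an open \emph{ordinary} stratum and a closed \emph{supersingular} one. This stratification is due to Herzig, and Cass and P\'epin \cite{CP21} recovered it from constant term functors on perverse $\bbF_p$-sheaves. We answer the locality question for $\GL_n$, for all $n$ and at all places, for the cusp forms having one Satake parameter in the ordinary stratum.

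\subsection{Locality over function fields}
Let $K$ be a global field of characteristic $p$, with ad\`ele ring $\bbA$. Let $E/\bbQ_p$ be a sufficiently large finite extension, with ring of integers $\cO$ and uniformizer $\varpi$. Let $n\geq2$ and let $B=TN$ be the upper triangular Borel subgroup of $G=\GL_n$.

Let $\pi=\bigotimes'_x\pi_x$ be an absolutely irreducible cuspidal automorphic representation of $G(\bbA)$ on $E$-valued functions, with central character of finite order. Every $f\in\pi$ has compact support modulo $G(K)$ and the center \cite{Har74}, so it has a $p$-adic sup norm $\|f\|$. Let $x$ be a place. A nonzero vector $w$ of $\pi^x:=\bigotimes'_{y\neq x}\pi_y$ defines an invariant norm $\xi\mapsto\|\xi\otimes w\|$ on $\pi_x$. These norms are equivalent, because $\pi^x$ is irreducible and $E[G(\bbA^x)]$ acts by bounded operators. We denote their common completion by $\widehat\pi_x$.

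\begin{defn}
A place $v$ is \emph{ordinary} for $\pi$ if $\pi_v$ is unramified and the eigenvalues $a_{v,1},\ldots,a_{v,n}$ of the standard Hecke operators are $p$-adic units. The representation $\pi$ is \emph{ordinary} if it has an ordinary place.
\end{defn}

If $\pi$ is ordinary then almost all places are ordinary, and there is a unique continuous character
$$\alpha\colon T(K)\backslash T(\bbA)\longrightarrow\cO^\times$$
such that $\pi_v\cong\Ind_{\overline B}^G\alpha_v$ at the ordinary places, cf. \ref{unitroot}. We call it the \emph{unit-root character}. It records the graded pieces of the generic slope filtration on the $F$-isocrystal attached to $\pi$ by T.~Abe \cite{Ab18}. In particular $\alpha_x$ depends only on the restriction of this isocrystal to the punctured disc at $x$. Our main result is the following, cf. \ref{mainproofs}.

\begin{thm}\label{thmA}
Let $\pi$ and $\pi'$ be ordinary cuspidal representations of $\GL_n$ over function fields $K$ and $K'$, with unit-root characters $\alpha$ and $\alpha'$. Let $x$ and $x'$ be any places, and fix an isomorphism of local fields $K_x\cong K'_{x'}$. The following are equivalent.
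\begin{enumerate}[{\normalfont(i)}]
\item $\alpha_x=\alpha'_{x'}$.
\item The Banach representations $\widehat\pi_x$ and $\widehat\pi'_{x'}$ are topologically isomorphic.
\item There is an isomorphism $\pi_x\cong\pi'_{x'}$ which extends to an isomorphism of the completions.
\end{enumerate}
\end{thm}

Thus $\alpha_x\mapsto\widehat\pi_x$ is a well-defined and injective $p$-adic local correspondence on the parameters which come from ordinary cusp forms. That $\alpha_x$ determines the smooth representation $\pi_x$ is an automorphic counterpart of Tsuzuki's minimal slope theorem \cite{Ts23}, which we do not use.

\begin{exmp}
The cuspidal representation attached to a non-isotrivial elliptic curve $A/K$ is ordinary. At any place, whatever the reduction, its completion is classified by the character of the local Galois group on the rank one module $\varprojlim A(\overline K)[p^r]$.
\end{exmp}

\subsection{The local characterization}
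Let $F$ be a local field of characteristic $p$, and write $\Ord_N$ for Emerton's functor of ordinary parts along $B$.

\begin{defn}\label{defess}
A unitary Banach representation $\Pi$ of $\GL_n(F)$, with unit ball $\Pi^\circ$, is \emph{essential} if it is admissible and $\Ord_NV\neq0$ for every nonzero subrepresentation $V\subset\Pi^\circ/\varpi$. It is \emph{of type $\beta$} if $\Ord_N\Pi$ is a line on which $T(F)$ acts by the character $\beta$. We apply the same words to an invariant norm on a smooth representation if they apply to its completion.
\end{defn}

This condition is modelled on the essentially AIG lattices of Emerton and Helm \cite{EH14}, with ordinary parts in place of Whittaker coinvariants. Theorem \ref{thmA} follows from a local and a global statement, cf. \ref{uniqueness} and \ref{mainproofs}.

\begin{thm}\label{thmB}
Let $\beta\colon T(F)\to\cO^\times$ be a continuous character. Up to isomorphism, at most one absolutely irreducible smooth representation of $\GL_n(F)$ over $E$ carries an essential norm of type $\beta$. This norm is unique up to a scalar.
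\end{thm}

At an ordinary place $v$, let $w_v\in\pi_v=\Ind_{\overline B}^G\alpha_v$ be the function supported on $\overline B(K_v)N(\cO_v)$ and equal to $1$ on $N(\cO_v)$.

\begin{thm}\label{thmC}
Let $v$ be an ordinary place of $\pi$.
\begin{enumerate}[{\normalfont(i)}]
\item For every place $x\neq v$ and every nonzero $w\in\pi^{x,v}$, the norm $\xi\mapsto\|\xi\otimes w_v\otimes w\|$ on $\pi_x$ is essential of type $\alpha_x$.
\item Up to a scalar, the module of $\cO$-valued forms in $w_v\otimes\pi^v$ is the restricted tensor product of the unit balls of these local norms.
\end{enumerate}
\end{thm}

In particular, the lattice which these integral forms cut out in any type of $\pi_x$, tame or wild, depends up to homothety only on $\alpha_x$. This is the analogue of Breuil's lattice conjecture. The next consequence holds even when $\pi_x$ is supercuspidal.

\begin{cor}\label{corsocle}
The representation $\widehat\pi_x$ has a smallest nonzero closed subrepresentation. It is the closure of the image of the continuous principal series $\Ind_{\overline B}^G\alpha_x$. For the essential norm, $\widehat\pi_x^{\,\circ}/\varpi$ has a unique irreducible subrepresentation, which is a quotient of $\Ind_{\overline B}^G\overline\alpha_x$.
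\end{cor}

\begin{rmrk}
We do not determine which characters $\beta$ occur, and Theorems \ref{thmA} and \ref{thmC} do not cover cusp forms without an ordinary place. Also, $\widehat\pi_x$ is the closure of the classical vectors. We make no claim about the possibly larger Hecke eigenspace in all $p$-adic automorphic forms.
\end{rmrk}

\subsection{Relation to mod $p$ Satake parameters}
In this subsection $G$ is any split connected reductive group over $K$. Let $k$ be an algebraically closed field of characteristic $p$. Let $\cA_G$ be the space of functions $G(K)\backslash G(\bbA)\to k$ which are fixed by some compact open subgroup. The following is proved in \ref{shapes}.

\begin{thm}\label{thmD}
Let $x\neq v$ be places, and let $\sigma_x$ and $\sigma_v$ be irreducible admissible $k$-representations of $G(K_x)$ and $G(K_v)$. Suppose that there is a nonzero equivariant map $\sigma_x\otimes\sigma_v\to\cA_G$. Then $\sigma_x$ and $\sigma_v$ have their supersingular supports on the same standard Levi subgroup. In particular $\sigma_x$ is supersingular if and only if $\sigma_v$ is.
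\end{thm}

By \cite{He11,Ab13} this Levi subgroup determines the stratum of the Hecke eigenvalues. So if a restricted tensor product of irreducible admissible representations embeds in $\cA_G$, its Satake parameters all lie in one Herzig stratum.

\subsection{Obstructions to a direct approach}
For $n=2$ the Fourier expansion of a cusp form is a sum over $K^\times$, whose coefficients are explicit in terms of $\alpha$. For $n\geq3$ the sum runs over cosets in $\GL_{n-1}(K)$. It involves Whittaker functions away from the torus, and the dependence on $K$ cannot be read off from it. We therefore do not compute the sup norm. We prove that it has a property which only one norm can have.

\subsection{Proof strategy}
In characteristic $p$ the group $N(F)$ contains discrete cocompact subgroups $\Gamma$, and these are unions of finite $p$-groups. Modulo $\varpi^r$, the trace along a large finite subgroup of $\Gamma$ moves any vector of an admissible representation into a principal series. This gives a functional $\theta_\Gamma\colon\Pi\to\Ord_N\Pi$, which determines the norm when $\Pi$ is essential. The underlying nilpotence phenomenon was found by Hu \cite[Th.~5.1]{Hu12}, and Hauseux \cite{Hau18} used it to prove that ordinary parts are exact.

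Using a matrix identity as in the work of Pa\v sk\=unas \cite{Pa07}, we show that the ordinary part does not grow when a $B$-subrepresentation is replaced by its $G$-span. This allows a descent through mirabolic subgroups in the style of Gelfand--Kazhdan and Bernstein--Zelevinsky \cite{BZ76}. The outcome is that the ordinary part of a completion is generated by a single Whittaker vector. Applied to the direct sum of two completions, this gives Theorem \ref{thmB}.

Globally, a finite subgroup of $N(K)$ acts at two places at once, and this transfers the nonvanishing of ordinary parts from $v$ to $x$. To identify $\Ord_N\widehat\pi_x$, we adapt the expansion of Piatetski-Shapiro and Shalika \cite{Sha74} to $p$-adic measures.

\subsection{Outline}
Section \ref{sec2} constructs $\theta_\Gamma$ for split reductive groups. Section \ref{sec3} proves Theorem \ref{thmB}. Section \ref{sec4} shows that the sup norm is essential, and Section \ref{sec5} computes its type and completes the proofs for $\GL_n$. Section \ref{sec6} proves Theorem \ref{thmD}.

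\bigskip
\textbf{Notation.}
We assume $\mu_p\subset E$. Norms are ultrametric and take values in $|E|$. A place $y$ has completion $K_y$, ring of integers $\cO_y$, uniformizer $t_y$ and residue field of size $q_y$. Its normalized absolute value $|\cdot|_y$ takes values in $\bbQ\subset E$. A superscript $x$ means that the place $x$ is omitted.

In a split reductive group with Borel subgroup $B=TN$, we write $P=MU$ for a standard parabolic subgroup, $\overline P$ for its opposite and $Z_M$ for the center of $M$. Induction is unnormalized. For a group $H$ acting on a module containing $W$, we write $HW$ for the span of the translates of $W$.

\section{Some general properties of ordinary parts in characteristic $p$}\label{sec2}
\numberwithin{defn}{subsection}

In this section $F=\bbF_q(\!(t)\!)$ and $G$ is a split connected reductive group over $F$. We identify groups with their $F$-points. The ring $R$ is $\cO/\varpi^r$ or a field of characteristic $p$.

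\subsection{Traces along lattices}
The group $U$ is an increasing union of compact open pro-$p$ subgroups. A \emph{lattice} in $U$ is a discrete cocompact subgroup. The congruence subgroups of $U(\bbF_q[t^{-1}])$ are lattices, and any compact subset of $U\setminus\{1\}$ is avoided by one of them. For a finite subgroup $\Delta$ we set $\Tr_\Delta=\sum_{\gamma\in\Delta}\gamma$.

\begin{defn}
Let $H\subset U$ be a closed subgroup and $V$ a smooth $R[H]$-module. We set
$$\Ord_HV:=\varinjlim_{H_0}V^{H_0}.$$
Here $H_0$ runs over the compact open subgroups of $H$, and for $H_0\subset H_1$ the transition map is the trace $\xi\mapsto\sum_{h\in H_1/H_0}h\xi$.
\end{defn}

This functor is left exact. It kills trivial representations if $H$ is not compact. A group which acts on $V$ and contains $H$ as a normal subgroup acts on $\Ord_HV$.

\begin{lem}\label{cocompact}
Let $H\subset H'$ be closed subgroups of $U$, with $H$ normal in $H'$ and $H'=HC$ for a compact subgroup $C$. Then $\Ord_{H'}V=(\Ord_HV)^C$ for every smooth $R[H']$-module $V$.
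\end{lem}

\begin{proof}
Exhaust $H'$ by compact open subgroups $C\subset H'_1\subset H'_2\subset\cdots$ and set $H_m=H\cap H'_m$. Then $H'_m=H_mC$ and $H'_{m+1}/H'_m=H_{m+1}/H_m$. Hence $V^{H'_m}=(V^{H_m})^C$, compatibly with traces. Taking $C$-invariants commutes with filtered colimits of smooth representations.
\end{proof}

\begin{cor}\label{traces}\leavevmode
\begin{enumerate}[{\normalfont(i)}]
\item For a smooth $R[N]$-module $V$ we have $\Ord_NV=\Ord_{N\cap M}\Ord_UV$.
\item Let $V$ be a smooth $R[U]$-module with $\Ord_UV=0$, let $\Gamma\subset U$ be a lattice and let $\xi\in V$. Then $\Tr_\Delta\xi=0$ for every sufficiently large finite subgroup $\Delta\subset\Gamma$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), apply \ref{cocompact} to $U\subset UC\subset N$, and take the colimit over the compact open subgroups $C\subset N\cap M$.

For (ii), let $(Z_i)$ be the upper central series of $U$ and let $H_i$ be the closure of $\Gamma Z_i$. This is a finite chain from $\Gamma$ to $U$, in which each group is normal and cocompact in the next. A nonzero smooth representation of a pro-$p$ group over $R$ has nonzero invariants. So by \ref{cocompact}, $\Ord_{H_{i+1}}V=0$ implies $\Ord_{H_i}V=0$. Thus $\Ord_\Gamma V=0$, and the class of $\xi\in V^{\{1\}}$ vanishes in the colimit.
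\end{proof}

\subsection{The lattice functional}
Fix a compact open subgroup $U_0\subset U$ and $z\in Z_M$ such that the groups $z^mU_0z^{-m}$ decrease to $\{1\}$. Let $h=\sum_{u\in U_0/zU_0z^{-1}}uz$ be the Hecke operator on $V^{U_0}$. The groups $z^{-m}U_0z^m$ exhaust $U$, so $\Ord_UV=V^{U_0}[h^{-1}]$.

For a representation $O$ of $M$, we identify $C_c^\infty(U,O)$ with the functions in $\Ind_{\overline P}^GO$ supported on $\overline PU$. The group $U$ acts on it by right translation, and $(m\phi)(u)=m\phi(m^{-1}um)$ for $m\in M$. The next result is due to Emerton \cite{Em10}, and to Vign\'eras \cite{Vi16} in characteristic $p$; see also \cite[\S1, \S2.2]{Hau18}.

\begin{thm}\label{emerton}
Let $V$ be an admissible smooth $R[G]$-module.
\begin{enumerate}[{\normalfont(i)}]
\item The module $V^{U_0}$ is a union of $h$-stable submodules of finite length. Hence it is the direct sum of a part on which $h$ is locally nilpotent and a part on which $h$ is invertible. Each $e\in\Ord_UV$ has a unique lift $\tilde e$ in the second part.
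\item The representation $\Ord_UV$ of $M$ is admissible, and is Emerton's $\Ord_PV$.
\item There is a natural $G$-equivariant map $\iota\colon\Ind_{\overline P}^G\Ord_UV\to V$ with $\iota(1_{U_0}\otimes e)=\tilde e$.
\end{enumerate}
\end{thm}

\begin{prop}\label{theta}
Let $V$ be admissible, let $W\subset V$ be a submodule stable under $Z_MU$, and let $\Gamma\subset U$ be a lattice.
\begin{enumerate}[{\normalfont(i)}]
\item The map $\iota$ embeds $C_c^\infty(U,\Ord_UW)$ in $W$.
\item Let $\xi\in W$. For all sufficiently large finite subgroups $\Delta\subset\Gamma$, the vector $\Tr_\Delta\xi$ lies in $C_c^\infty(U,\Ord_UW)$, and its value
$$\theta_\Gamma(\xi):=(\Tr_\Delta\xi)(1)$$
is independent of $\Delta$.
\item We have $\theta_\Gamma(W)=\Ord_UW$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $O=\Ord_UW\subset\Ord_UV$. The submodule $W^{U_0}$ is $h$-stable, so it inherits the decomposition of \ref{emerton} (i). Hence $\tilde e\in W$ for $e\in O$. The functions $1_{U_0}\otimes e$ generate $C_c^\infty(U,O)$ under $Z_MU$, so $\iota$ maps this module to $W$.

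Summing a function over the cosets of a compact open subgroup identifies $\Ord_UC_c^\infty(U,O)$ with $O$, and then $\Ord_U(\iota)$ is the identity. So the kernel of $\iota$ on $C_c^\infty(U,O)$ has zero ordinary part. If $\phi\neq0$, there is a lattice whose translates of the support of $\phi$ are disjoint, and no trace along this lattice kills $\phi$. By \ref{traces} (ii) the kernel is zero. This proves (i).

For a compact open subgroup of $U$, the module $C_c^\infty(U,O)$ is a direct sum of coinduced modules, hence acyclic. Therefore $\Ord_U(W/C_c^\infty(U,O))=0$, and \ref{traces} (ii) gives the first half of (ii). If $\phi=\Tr_\Delta\xi$ lies in $C_c^\infty(U,O)$ and $\Delta'\supset\Delta$, then $(\Tr_{\Delta'}\xi)(1)=\sum_{\gamma\in\Delta'/\Delta}\phi(\gamma)$. This stabilizes because $\phi$ has compact support.

Finally $\theta_\Gamma(\phi)=\sum_{\gamma\in\Gamma}\phi(\gamma)$ for any $\phi\in C_c^\infty(U,O)$, and (iii) follows.
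\end{proof}

The linear map $\theta_\Gamma\colon V\to\Ord_UV$ is $\Gamma$-invariant and natural in $V$. It satisfies
\begin{equation}\label{thetaconj}
\theta_{m\Gamma m^{-1}}(m\xi)=m\,\theta_\Gamma(\xi),\qquad m\in M.
\end{equation}
By \ref{theta} (iii), the functor $\Ord_U$ commutes with sums of $Z_MU$-stable submodules of $V$.

\subsection{Subrepresentations of the Borel subgroup}

\begin{prop}\label{borel}
Let $V$ be admissible and let $W\subset V$ be $B$-stable. Then $\Ord_N(GW)=\Ord_NW$.
\end{prop}

\begin{proof}
Suppose first that $G$ has semisimple rank one. Let $O=\Ord_NW$ and $V_1=\iota(\Ind_{\overline B}^GO)$. The group $N$ acts trivially on $V_1/C_c^\infty(N,O)$, so $\Ord_NV_1=O$. Hence $\Ord_N(W+V_1)=O$, and it suffices to show that $W+V_1$ is $G$-stable.

In $\SL_2(F)$ let $s=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For $\lambda\neq0$ we have
$$s\begin{pmatrix}1&\lambda\\0&1\end{pmatrix}=b_\lambda\begin{pmatrix}1&0\\\lambda^{-1}&1\end{pmatrix},\qquad b_\lambda=\begin{pmatrix}-\lambda^{-1}&1\\0&-\lambda\end{pmatrix}.$$
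We map this identity to $G$ by the root homomorphism. Let $\xi\in W$. Choose a lattice $\Gamma\subset N=F$ whose nonzero elements $\lambda$ are so large that the lower triangular factor fixes $\xi$. For large $\Delta\subset\Gamma$ we have $\Tr_\Delta\xi\in V_1$ by \ref{theta}. Therefore
$$s\xi=s\Tr_\Delta\xi-\sum_{\lambda\in\Delta\setminus\{0\}}b_\lambda\xi\in V_1+W.$$
Since $B$ and $s$ generate $G$, this settles the rank one case.

In general let $P=MU$ correspond to one simple root. Then $PW=\sum_{m\in M}mW$ is a sum of $Z_MU$-stable submodules, so $\Ord_U(PW)=M\Ord_UW$. Apply the rank one case to the admissible representation $\Ord_UV$ of $M$. With \ref{traces} (i) it gives $\Ord_N(PW)=\Ord_NW$. The module $PW$ is again $B$-stable, and $G$ is a finite product of such subgroups $P$, so we conclude by iteration.
\end{proof}

\subsection{Banach representations}
A unitary Banach representation $\Pi$ of $G$ is \emph{admissible} if each $\Pi^\circ/\varpi^r$ is smooth and admissible. Closed subrepresentations and finite direct sums of admissible representations are admissible.

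Let $\Pi$ be admissible and let $Y\subset\Pi$ be a closed subspace stable under $Z_MU$. Then $Y^\circ/\varpi^r\subset\Pi^\circ/\varpi^r$. The sequences
$$0\to Y^\circ/\varpi^s\xrightarrow{\varpi^r}Y^\circ/\varpi^{r+s}\to Y^\circ/\varpi^r\to0$$
stay exact under $\Ord_U$, by \ref{theta} (iii) and the naturality of $\theta_\Gamma$. Hence $\varprojlim_r\Ord_U(Y^\circ/\varpi^r)$ is the unit ball of a Banach space $\Ord_UY$, and its reduction modulo $\varpi^r$ is $\Ord_U(Y^\circ/\varpi^r)$. In particular $\Ord_U\Pi$ is an admissible representation of $M$, with $\Ord_UY$ as a closed subspace.

In the limit we get maps $\theta_\Gamma\colon\Pi\to\Ord_U\Pi$ and $\iota\colon\Ind_{\overline P}^G\Ord_U\Pi\to\Pi$ of norm at most $1$, where the induction consists of continuous functions. Both are natural for continuous equivariant maps.

\begin{lem}\label{banach}\leavevmode
\begin{enumerate}[{\normalfont(i)}]
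\item We have $\theta_\Gamma(Y)=\Ord_UY$.
\item The map $\iota$ is an isometry on the space $C_c(U,\Ord_U\Pi)$ of continuous compactly supported functions.
\item If $Y$ is $B$-stable, then $\Ord_N\overline{GY}=\Ord_NY=\Ord_{N\cap M}\Ord_UY$.
\item If $Y'\subset Y$ is closed and $Z_MU$-stable, and $U$ acts trivially on $Y/Y'$, then $\Ord_UY'=\Ord_UY$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (i) and (ii) can be checked on unit balls modulo $\varpi$, where they are \ref{theta}.

For (iii), let $\Gamma$ be a lattice in $N$, and let $g\in G$ and $\xi\in Y^\circ$. By \ref{borel}, the reduction of $\theta_\Gamma(g\xi)$ lies in $\Ord_N(Y^\circ/\varpi^r)$ for all $r$. Hence $\theta_\Gamma(g\xi)\in\Ord_NY$. The first equality follows by continuity and (i), and the second is \ref{traces} (i).

Part (iv) follows from left exactness modulo $\varpi^r$, since $\Ord_U$ kills trivial representations.
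\end{proof}

\section{Essential completions for $\GL_n$}\label{sec3}

\subsection{Fourier coefficients along an abelian radical}
Suppose that $U$ is a vector group, and fix a $\bbQ$-valued Haar measure on it. Let $\Pi$ be admissible and let $\xi\in\Pi$ be fixed by an open subgroup of $U$. For a smooth character $\chi\colon U\to\mu_p$, choose a lattice $\Lambda\subset\ker\chi$ and set
$$e_\chi(\xi):=\int_{\Lambda\backslash U}\chi(u)^{-1}\theta_\Lambda(u\xi)\,du\in\Ord_U\Pi.$$
The integral is a finite sum.

\begin{lem}\label{fourier}
The vector $e_\chi(\xi)$ is independent of $\Lambda$. For $u\in U$ and $m\in M$ we have
$$e_\chi(u\xi)=\chi(u)e_\chi(\xi),\qquad e_\chi(m\xi)=\delta_P(m)\,m\,e_{\chi^m}(\xi),$$
where $\chi^m(u)=\chi(mum^{-1})$ and $\delta_P$ is the modulus character. For any lattice $\Lambda$, the vector $\theta_\Lambda(\xi)$ is a finite linear combination of the $e_\chi(\xi)$.
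\end{lem}

\begin{proof}
We may assume $\xi\in\Pi^\circ$. Let $U'$ be a compact open subgroup which fixes $\xi$, lies in $\ker\chi$ and meets $\Lambda$ trivially. For a large compact open subgroup $U''$ we have
$$\sum_{u\in U''/U'}\chi(u)^{-1}u\xi=\sum_{u\in\Lambda\backslash U/U'}\chi(u)^{-1}\Tr_{\Lambda\cap U''}(u\xi).$$
Fix $r$ and let $U''$ grow. Modulo $\varpi^r$ the right side becomes a function on $U$, whose value at $1$ is $e_\chi(\xi)/\vol(U')$. The left side does not involve $\Lambda$, and one $U'$ serves for any two lattices. This proves independence.

The two formulas follow by a change of variables and (\ref{thetaconj}). The last assertion is Fourier inversion on a finite quotient of $\Lambda\backslash U$.
\end{proof}

\subsection{The Whittaker vector}\label{mirabolic}
Now let $G=\GL_n(F)$. A nontrivial smooth character $\psi$ of $F$ defines the character $u\mapsto\psi(\sum_iu_{i,i+1})$ of $N$, also denoted by $\psi$.

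For $1\leq j\leq n$ let $M_j=\GL_j\times\GL_1^{n-j}$, with center $Z_j$, and let $N_j=N\cap M_j$. Let $Q_j=\GL_{j-1}\ltimes U_j$ be the mirabolic subgroup of $\GL_j$, where $U_j\cong F^{j-1}$ is the last column. Thus $Q_1=U_1=1$. For $j\geq2$ the group $Z_jQ_j=M_{j-1}U_j$ is a standard parabolic subgroup of $M_j$, and $Q_{j-1}$ is the stabilizer of $\psi|_{U_j}$ in $\GL_{j-1}$. For an admissible representation $\Pi$ of $G$ we set
$$\Pi_n=\Pi,\qquad\Pi_{j-1}=\Ord_{U_j}\Pi_j.$$
Then $\Pi_j$ is an admissible representation of $M_j$, and $\Pi_1=\Ord_N\Pi$.

\begin{prop}\label{whittaker}
Let $Y\subset\Pi$ be a $Q_n$-stable subspace on which $Q_n$ acts smoothly. There is a linear map $e\colon Y_{N,\psi}\to\Ord_N\Pi$ on the twisted coinvariants such that
$$\Ord_N\overline{GY}=\overline{T\,e(Y_{N,\psi})}.$$
\end{prop}

\begin{proof}
Define $Y_j\subset\Pi_j$ by $Y_n=Y$ and $Y_{j-1}=e_\psi(Y_j)$, where $e_\psi$ is taken along $U_j$. By \ref{fourier}, this map commutes with $Q_{j-1}$ up to the character $\delta_P$, which is smooth and trivial on unipotent elements. So each $Y_j$ is a smooth representation of $Q_j$, and the composite $e\colon Y\to Y_1$ factors through $Y_{N,\psi}$.

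We claim that for $j\geq2$,
\begin{equation}\label{descent}
\Ord_{U_j}\overline{Z_jY_j}=\overline{M_{j-1}Y_{j-1}}.
\end{equation}
The left side is closed, is $M_{j-1}$-stable and contains $Y_{j-1}$. For the other inclusion, let $Y'$ be the span of the vectors $u\xi-\xi$ with $u\in U_j$ and $\xi\in Y_j$. By \ref{banach} (iv) and (i), the left side is the closure of $\theta_\Lambda(Z_jY')$. The coefficient at the trivial character vanishes on $Z_jY'$, and every other character of $U_j$ is conjugate to $\psi$ under $\GL_{j-1}$. So \ref{fourier} gives $\theta_\Lambda(Z_jY')\subset M_{j-1}Y_{j-1}$. This proves (\ref{descent}).

The space $\overline{Z_jY_j}$ is stable under $B\cap M_j$. By \ref{banach} (iii) for the group $M_j$,
$$\Ord_{N_j}\overline{M_jY_j}=\Ord_{N_j}\overline{Z_jY_j}=\Ord_{N_{j-1}}\overline{M_{j-1}Y_{j-1}}.$$
This space is therefore independent of $j$. It is $\Ord_N\overline{GY}$ for $j=n$, and $\overline{TY_1}$ for $j=1$.
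\end{proof}

\subsection{Uniqueness}\label{uniqueness}
Fix a lattice $\Gamma\subset N$ and write $\theta=\theta_\Gamma$.

\begin{lem}\label{normformula}
If $\Pi$ is essential, then $\|\xi\|=\max_{g\in G}\|\theta(g\xi)\|$ for all $\xi\in\Pi$.
\end{lem}

\begin{proof}
We may assume $\|\xi\|=1$. The reduction of $\xi$ generates a nonzero subrepresentation $V\subset\Pi^\circ/\varpi$, and $\theta(V)=\Ord_NV\neq0$. So some $\theta(g\xi)$ has norm $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\pi_1$ and $\pi_2$ be absolutely irreducible smooth representations with essential norms of type $\beta$, and let $\widehat\pi_1$ and $\widehat\pi_2$ be their completions. Since $\Ord_N\widehat\pi_i\neq0$, we have $(\pi_i)_{N,\psi}\neq0$ by \ref{whittaker}.

Let $\tau$ be the compact induction of $\psi$ from $N$ to $Q_n$. By \cite[\S5]{BZ76}, $\tau$ embeds in every smooth representation of $Q_n$ with nonzero $(N,\psi)$-coinvariants, and $\dim\tau_{N,\psi}=1$. Choose embeddings $\tau\subset\pi_i$. Let $Y\subset\pi_1\oplus\pi_2$ be the diagonal copy of $\tau$.

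Apply \ref{whittaker} to $Y\subset\widehat\pi_1\oplus\widehat\pi_2$. The torus acts on the plane $\Ord_N\widehat\pi_1\oplus\Ord_N\widehat\pi_2$ by the scalar $\beta$. Hence $\theta(GY)$ lies in a line of this plane. By \ref{normformula} this line is neither of the two axes, since both projections of $Y$ are nonzero. So there is a constant $c>0$ such that
$$\|\theta(\xi_2)\|=c\,\|\theta(\xi_1)\|\quad\text{for all }(\xi_1,\xi_2)\in GY.$$
Using \ref{normformula} again, we get $\|\xi_2\|=c\|\xi_1\|$ on $GY$. The two projections $GY\to\pi_i$ are thus injective, and they are surjective by irreducibility. So $GY$ is the graph of an isomorphism $\pi_1\cong\pi_2$ which multiplies norms by $c$. If $\pi_1=\pi_2$ this isomorphism is a scalar, by Schur's lemma.
\end{proof}

\section{The completion of an ordinary cusp form}\label{sec4}

In this section and the next, $\pi$ is an ordinary cuspidal representation of $\GL_n(\bbA)$.

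\subsection{The unit-root character}

\begin{prop}\label{unitroot}
Almost all places are ordinary for $\pi$. There is a unique continuous character $\alpha\colon T(K)\backslash T(\bbA)\to\cO^\times$ such that, at every ordinary place $v$, the character $\alpha_v$ is unramified and $\pi_v\cong\Ind_{\overline B}^G\alpha_v$. On the center, $\alpha$ is the central character of $\pi$.
\end{prop}

\begin{proof}
By \cite{Ab18} and a Tate twist, there is an overconvergent $F$-isocrystal on the unramified locus of $\pi$ whose Frobenius at $v$ has characteristic polynomial
$$\sum_{i=0}^n(-1)^iq_v^{i(i-1)/2}a_{v,i}X^{n-i},\qquad a_{v,0}=1.$$
The $a_{v,i}$ are integral, since Hecke operators do not increase the sup norm. So each Newton polygon lies on or above the polygon with slopes $0,1,\ldots,n-1$, with equality exactly at the ordinary places. By Grothendieck's specialization theorem, these places form a dense open subset.

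On this open subset, Katz's slope filtration has graded pieces of rank one. By Crew's theorem they are Tate twists of continuous characters of the fundamental group; see \cite[\S\S3--4]{Ke22} for these three results. Class field theory gives id\`ele class characters $\alpha_1,\ldots,\alpha_n$, such that the roots at an ordinary place $v$ are the $q_v^{i-1}\alpha_i(t_v)$. The roots have distinct valuations, so they lie in $E$. By Chebotarev's theorem, $\alpha=(\alpha_i)$ takes values in $\cO^\times$, is unique, and has the stated restriction to the center.

Finally $\pi_v$ is generic \cite{Sha74}. A generic unramified representation of $\GL_n$ is the full principal series attached to any ordering of its Satake parameter \cite[Th.~9.7]{Ze80}.
\end{proof}

\subsection{Admissibility}

\begin{lem}\label{finite}
Let $k$ be a field, $D$ an effective divisor and $y$ a place outside $D$. Consider the $k$-valued functions on $G(K)\backslash G(\bbA)$ of level $D$, with a given central character and given Hecke eigenvalues at $y$. They form a finite-dimensional space.
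\end{lem}

\begin{proof}
View such an $f$ as a function on rank $n$ vector bundles trivialized along $D$. Let $P_\cE\colon[0,n]\to\mathbb R$ be the concave Harder--Narasimhan polygon of a bundle $\cE$, and set
$$s(\cE)=\sum_{j=1}^n\Big(P_\cE(j)-\frac jn\deg\cE\Big)\in\frac1{n!}\bbZ_{\geq0}.$$
Let $d=\deg y$. The bundles whose consecutive slopes differ by at most $d$ form finitely many orbits under the center. Suppose that $f$ vanishes on them. We prove that $f(\cE)=0$ for all $\cE$, by induction on $s(\cE)$.

Let $\cF\subset\cE$ be a step of the filtration, of rank $i$, at which the slope drops by more than $d$. Let $\cE'$ be the kernel of $\cE\to\cE|_y\to\cF|_y$, for some retraction on the fiber. It is an extension of $\cE/\cF$ by $\cF(-y)$. Hence $P_{\cE'}(j)=P_\cE(j)-d\min(i,j)$, and $s(\cE')<s(\cE)$. So $f(\cE')=0$, and the Hecke relation gives
$$\sum_{\cE''}f(\cE'')=0,$$
where $\cE'\subset\cE''\subset\cE'(y)$ and $\cE''/\cE'$ has length $i$. One of the terms is $f(\cE)$.

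If $\cG\subset\cE''$ has rank $j$, then $\cG/(\cG\cap\cE')$ has length at most $\min(i,j)$. Hence $P_{\cE''}\leq P_\cE$. Suppose that equality holds, and let $\cG$ be the rank $i$ step of $\cE''$. Then $\cG\cap\cE'$ has degree at least $P_{\cE'}(i)$, so it equals $\cF(-y)$. This forces $\cG=\cF$ and $\cE''=\cE'+\cF=\cE$. All the other terms thus have smaller $s$, and they vanish by induction.
\end{proof}

\subsection{Transfer between two places}
The following lemma holds for the unipotent radical $U$ of a standard parabolic subgroup in any split reductive group over $K$.

\begin{lem}\label{transfer}
Let $x\neq v$ be places and let $k$ be a field of characteristic $p$. Let $V$ be a smooth $k[U(K_x)]$-module with $\Ord_UV=0$, and let $U'\subset U(\bbA^{x,v})$ be a compact open subgroup. Then every bilinear form on $V\times C_c^\infty(U(K_v),k)$ which is invariant under $U(K)\cap U'$ is zero.
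\end{lem}

\begin{proof}
Let $\xi\in V$, and let $\phi$ be fixed by a compact open subgroup $U'_v\subset U(K_v)$. Since $U(K)$ is discrete and cocompact in $U(\bbA)$, the group $\Gamma=U(K)\cap U'U'_v$ is a lattice in $U(K_x)$. By \ref{traces} (ii) it has a finite subgroup $\Delta$ with $\Tr_\Delta\xi=0$. This group fixes $\phi$ and acts freely on $U(K_v)$, so $\phi=\Tr_\Delta\phi'$ for some $\phi'$. Hence $\langle\xi,\phi\rangle=\langle\Tr_\Delta\xi,\phi'\rangle=0$.
\end{proof}

\begin{prop}\label{essential}
Let $v\neq x$ be an ordinary place, and let $W\subset\pi^{x,v}$ be a finite-dimensional subspace. Then the norm $\xi\mapsto\|\xi\otimes w_v\|$ on $\pi_x\otimes W$ is essential.
\end{prop}

\begin{proof}
Let $L$ be the unit ball and $k=\cO/\varpi$. Reduction embeds $L/\varpi$ in the $k$-valued functions on $G(K)\backslash G(\bbA)$. Apply \ref{finite} at a place $y\neq x,v$ where $W$ is spherical. It shows that $L/\varpi$ is admissible, and hence so is each $L/\varpi^r$.

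Since $\alpha_v$ takes unit values, $w_v$ generates $C_c^\infty(N(K_v),\cO)\subset\pi_v$ over $\cO[B(K_v)]$. So $\xi\otimes\phi$ is an $\cO$-valued form for all $\xi\in L$ and $\phi\in C_c^\infty(N(K_v),\cO)$. Evaluation at $g\in G(\bbA^{x,v})$ thus gives a bilinear form on $L/\varpi\times C_c^\infty(N(K_v),k)$. It is invariant under $N(K)\cap N'$, for any compact open subgroup $N'\subset N(\bbA^{x,v})$ which fixes $gW$ pointwise.

Let $V\subset L/\varpi$ be a subrepresentation with $\Ord_NV=0$. By \ref{transfer}, the functions in $V$ vanish on $G(K)G(\bbA^{x,v})$. This set is dense in $G(\bbA)$ by weak approximation, so $V=0$.
\end{proof}

\section{The ordinary part of the completion}\label{sec5}

Fix a place $x$ and set $F=K_x$. Let $\Pi=\widehat\pi_x$, with an essential norm from \ref{essential}. By \ref{normformula} we have $\Ord_N\Pi\neq0$. Our aim is to show that it is the character $\alpha_x$.

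\subsection{Fourier coefficients of measures}

\begin{defn}
Let $\Lambda$ be a lattice in $F^d$. A function $h\colon\Lambda\to E$ is \emph{almost polynomial} if its iterated differences
$$\sum_{I\subset\{1,\ldots,s\}}(-1)^{|I|}\,h\Big(a+\sum_{i\in I}b_i\Big)$$
tend to $0$ as $s\to\infty$, uniformly in $a,b_1,\ldots,b_s\in\Lambda$. A \emph{cone} in $F^d$ is a nonempty open subset which is stable under multiplication by some scalar of absolute value greater than $1$.
\end{defn}

Constants are almost polynomial. So is the Fourier transform of a bounded $E$-valued measure on the compact dual of $\Lambda$. Indeed, characters take values in $\mu_p$, so an $s$-fold difference is the integral of a function divisible by $(1-\zeta_p)^s$.

\begin{lem}\label{cone}
Let $h$ be almost polynomial on $\Lambda$. Let $\Lambda_1\subset\Lambda$ be a sublattice, $a\in\Lambda$, $C$ a cone and $\varepsilon\geq0$. If $|h|\leq\varepsilon$ on $(a+\Lambda_1)\cap C$, then $|h(a)|\leq\varepsilon$.
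\end{lem}

\begin{proof}
A cone contains arbitrarily large balls, and $\Lambda_1$ is cocompact. So for any finite set $\Sigma\subset F^d$ there is $b\in\Lambda_1$ with $b+\Sigma\subset C$. We can therefore choose $b_1,b_2,\ldots\in\Lambda_1$ successively, so that $a+\sum_{i\in I}b_i\in C$ for every nonempty finite set $I$. In the $s$-fold difference, every term other than $h(a)$ then has absolute value at most $\varepsilon$. Now let $s\to\infty$.
\end{proof}

\subsection{The definition of the Whittaker functional}
Fix a nontrivial character $\psi\colon\bbA/K\to\mu_p$, and keep the notation of \ref{mirabolic}. For a row vector $a\in K^{j-1}$, let $\psi_a(u)=\psi(au)$ on the group $U_j(\bbA)$ of column vectors. The row vector $\epsilon=(0,\ldots,0,1)$ gives the restriction of the standard character of $N(\bbA)$.

By descending induction on $j$ we construct bilinear forms $\Theta_j\colon\Pi_j\times\pi^x\to E$, continuous in the first variable, such that
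\begin{align}
\Theta_j(\gamma\xi,\gamma w)&=|\det\gamma|_x^{\,j-n}\,\Theta_j(\xi,w),&&\gamma\in Q_j(K),\label{inv}\\
\Theta_j(\xi,uw)&=\psi(u)\,\Theta_j(\xi,w),&&u\in(U_{j+1}\cdots U_n)(\bbA^x).\label{equi}
\end{align}
For $\xi\in\Pi$ and $w\in\pi^x$, the tensor $\xi\otimes w$ is a uniform limit of cusp forms. We let $\Theta_n(\xi,w)$ be its value at $1$.

Suppose that $\Theta_j$ is defined, with $j\geq2$, and let $\xi\in\Pi_{j-1}$ and $w\in\pi^x$. Let $U'\subset U_j(\bbA^x)$ be a compact open subgroup fixing $w$, and let $\Lambda=U_j(K)\cap U'$. We view $C_c(U_j(F),\Pi_{j-1})$ inside $\Pi_j$ by $\iota$. Then $\phi\mapsto\Theta_j(\phi\otimes\xi,w)$ is a bounded $\Lambda$-invariant linear form on $C_c^\infty(U_j(F),E)$. So it defines a bounded measure $\mu_{\xi,w}$ on the compact group
$$U_j(F)/\Lambda\cong U_j(\bbA)/U_j(K)U'.$$
The characters of this group are the $\psi_a$ which are trivial on $U'$, and these $a$ form a lattice in $F^{j-1}$. For such $a$, and a compact open fundamental domain $\cD$ of $\Lambda$, set
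\begin{equation}\label{defTheta}
\Theta^a_{j-1}(\xi,w):=\vol(U')\int\psi_a\,d\mu_{\xi,w}=\vol(U')\,\Theta_j(\psi_a1_\cD\otimes\xi,w).
\end{equation}
Here $\vol$ is a fixed $\bbQ$-valued Haar measure on $U_j(\bbA^x)$. By strong approximation, shrinking $U'$ shrinks $\Lambda$ by the same index. Hence (\ref{defTheta}) does not depend on $U'$, and it is defined for all $a\in K^{j-1}$.

Let $m\in\GL_{j-1}(K)$. Using $mU'$ and $m\cD$ for the vector $mw$, we get from (\ref{inv}) that
\begin{equation}\label{conj}
\Theta^a_{j-1}(m\xi,mw)=|\det m|_x^{\,j-1-n}\,\Theta^{am}_{j-1}(\xi,w).
\end{equation}
Let $u\in U_j(\bbA^x)$ and choose $\gamma\in U_j(K)\cap uU'$. Moving $\gamma$ to the first variable gives $\Theta^a_{j-1}(\xi,uw)=\psi_a(u)\Theta^a_{j-1}(\xi,w)$. Thus $\Theta_{j-1}:=\Theta^\epsilon_{j-1}$ satisfies (\ref{inv}) and (\ref{equi}), and the induction is complete.

Up to a scalar, $\pi^x$ has a unique Whittaker functional \cite{Sha74}. Write it as $w\mapsto W_w(1)$, where $W_w$ is the Whittaker function of $w$. By (\ref{equi}) there is a continuous linear form $\ell$ on $\Pi_1=\Ord_N\Pi$ with
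$$\Theta_1(e,w)=\ell(e)\,W_w(1).$$

\subsection{The expansion principle}

\begin{prop}\label{qexp}
The kernel of $\ell$ contains no nonzero closed $T(F)$-stable subspace.
\end{prop}

\begin{proof}
Let $\cK_j=\{\xi\in\Pi_j:\Theta_j(\xi,\pi^x)=0\}$. It is closed and $Q_j(K)$-stable, hence $Q_j(F)$-stable. Set $M_0=M_1$ and $\Pi_0=\Pi_1$. We prove the following by descending induction on $j$; the case $j=1$ is the proposition.
\begin{quote}
$(*_j)$ If $Y\subset\Pi_{j-1}$ is a closed $M_{j-1}$-stable subspace and $C_c(U_j,Y)\subset\cK_j$, then $Y=0$.
\end{quote}
Since $G(K)G(\bbA^x)$ is dense in $G(\bbA)$, we have $\cK_n=0$. So $(*_n)$ follows from \ref{banach} (ii).

Assume $(*_j)$ with $j\geq2$. Let $Y\subset\Pi_{j-2}$ be closed and $M_{j-2}$-stable, and suppose that $\cC:=C_c(U_{j-1},Y)$ lies in $\cK_{j-1}$. Let $\xi\in\cC$. It comes from a section of an induced representation with compact support in the open cell. Hence there is an open neighborhood $\Omega$ of $1$ in $\GL_{j-1}(F)$ such that $m\xi\in\cC$ for all $m\in F^\times\Omega$. For $j=2$ this is clear, as $\cC=Y$.

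The last rows of the matrices in $F^\times\Omega$ form a cone $C$. Any $a\in K^{j-1}\cap C$ equals $\epsilon m$ for some $m\in\GL_{j-1}(K)\cap F^\times\Omega$, since the other rows can be approximated by rational ones. By (\ref{conj}) we get $\Theta^a_{j-1}(\xi,w)=0$ for all such $a$ and all $w$. By \ref{cone}, every Fourier coefficient of $\mu_{\xi,w}$ vanishes, so $\mu_{\xi,w}=0$. In other words,
$$C_c^\infty(U_j,E)\otimes\cC\subset\cK_j.$$

Let $Y'$ be the closed span of $\GL_{j-1}(F)\cC$. It is $M_{j-1}$-stable because $\cC$ is $Z_{j-1}$-stable. As $\cK_j$ is closed and $\GL_{j-1}(F)$-stable, it contains $C_c(U_j,Y')$. By $(*_j)$ we have $Y'=0$. Hence $\cC=0$ and $Y=0$.
\end{proof}

\subsection{Reciprocity}

\begin{prop}\label{recip}
For $t\in T(F)$ and $e\in\Ord_N\Pi$ we have $\ell(te)=\alpha_x(t)\ell(e)$.
\end{prop}

\begin{proof}
This holds for central $t$ by \ref{unitroot}. So fix $1\leq i<n$, and let $t(c)=\diag(c,\ldots,c,1,\ldots,1)$ with $i$ entries equal to $c$. We must show that
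$$\eta(c):=\alpha_x(t(c))^{-1}\ell(t(c)e)$$
is constant on $F^\times$. After scaling $e$ we may assume $|\eta|\leq1$.

\emph{Step 1: an almost polynomial function.} Choose a pure tensor $w\in\pi^x$ with $W_w=\prod_{y\neq x}W_y$ and $W_y(1)=1$ for all $y$. Applying (\ref{defTheta}) for $j=2,\ldots,i$ gives a vector $\xi\in\Pi_i$ with $\Theta_1(e,w)=\Theta_i(\xi,w)$. For $a\in K^\times$ the element $t(a)$ is central in $M_i$. So the same groups $U'$ and domains $\cD$ serve for $t(a)w$, and
$$\Theta_1(t(a)e,t(a)w)=\Theta_i(t(a)\xi,t(a)w).$$
Let $A\subset K$ be the ring of functions regular away from $x$, which is a lattice in $F$. The function $h(a):=\Theta_i^{a\epsilon}(\xi,w)$ is almost polynomial on $A$, since one group $U'$ serves for all $a\in A$. By (\ref{conj}) and the product formula, for $a\neq0$ we have
\begin{equation}\label{hformula}
h(a)=\ell(t(a)e)\prod_{y\neq x}|a|_y^{-i(n-i)}\,W_y(t(a)).
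\end{equation}

\emph{Step 2: its reduction modulo $\varpi^r$.} Fix $r$. Choose a finite set $S$ of places, not containing $x$, such that for $y\notin S\cup\{x\}$ the following hold: the place $y$ is ordinary, $\psi_y$ has conductor $\cO_y$, $W_y$ is spherical, and $q_y\in\varpi^r\cO$.

For such $y$ and $a\in A\setminus\{0\}$, write $t(a)\in\lambda(t_y)T(\cO_y)$. The cocharacter $\lambda$ is dominant. Shintani's formula \cite{Shi76} reads
$$|a|_y^{-i(n-i)}\,W_y(t(a))=\sum_\nu m_\lambda(\nu)\,q_y^{\rho(\lambda-\nu)}\,\alpha_y(\nu(t_y))\equiv\alpha_y(t(a))\pmod{\varpi^r}.$$
Here $m_\lambda(\nu)$ is the multiplicity of the weight $\nu$ in the representation of highest weight $\lambda$, and $\rho$ is half the sum of the positive roots.

Choose a nonzero ideal $\mathfrak a\subset A$ so small that, for $y\in S$ and $a\in1+\mathfrak a$, the factor at $y$ in (\ref{hformula}) is $1$ and $\alpha_y(t(a))\equiv1\pmod{\varpi^r}$. Since $\alpha$ is trivial on $T(K)$, we obtain
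$$h(a)\equiv\eta(a)\pmod{\varpi^r}\quad\text{for all nonzero }a\in1+\mathfrak a.$$

\emph{Step 3: conclusion.} In an admissible representation of the abelian group $T(F)$ over a finite ring, every vector has a finite orbit. As $\ell$ is bounded, it follows that $\eta$ modulo $\varpi^r$ is invariant under an open subgroup $F_1\subset F^\times$ of finite index. Let $c\in F^\times$. The coset $cF_1$ is a cone, and $h\equiv\eta(c)$ on $(1+\mathfrak a)\cap cF_1$. Applying \ref{cone} to $h-\eta(c)$ gives $\eta(1)=h(1)\equiv\eta(c)\pmod{\varpi^r}$. Since $r$ is arbitrary, $\eta$ is constant.
\end{proof}

\begin{cor}\label{type}
The space $\Ord_N\widehat\pi_x$ is a line, on which $T(K_x)$ acts by $\alpha_x$.
\end{cor}

\begin{proof}
The kernel of $\ell$ is $T(F)$-stable by \ref{recip}, so it is zero by \ref{qexp}.
\end{proof}

\subsection{Proofs of the main results for $\GL_n$}\label{mainproofs}

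\begin{proof}[Proof of Theorem \ref{thmC}]
Part (i) follows from \ref{essential} and \ref{type}.

For (ii), let $x\neq v$ and let $W\subset\pi^{x,v}$ be finite-dimensional. By Jacobson's density theorem, every endomorphism of $W$ is induced by an element of $E[G(\bbA^{x,v})]$. Hence the completion of $\pi_x\otimes W$ is topologically $\widehat\pi_x\otimes W$. Its ordinary part is $\Ord_N\widehat\pi_x\otimes W$, and its lattice functional is $\theta\otimes1$.

Let $e$ be a vector of norm $1$ in the line $\Ord_N\widehat\pi_x$. Choose a basis $(w_i)$ of $W$ such that $(e\otimes w_i)$ is orthonormal for the norm of this ordinary part. By \ref{essential} and \ref{normformula},
$$\Big\|\sum_i\xi_i\otimes w_v\otimes w_i\Big\|=\max_{g}\max_i\|\theta(g\xi_i)\|=\max_i\|\xi_i\|.$$
So the sup norm on $w_v\otimes\pi^v$ is the tensor product of the essential norm on $\pi_x$ and a norm on $\pi^{x,v}$. The latter is proportional to the sup norm on $\xi\otimes w_v\otimes\pi^{x,v}$, for any nonzero $\xi\in\pi_x$. We may therefore split off finitely many places, one at a time. Normalizing the local norms so that the chosen spherical vectors have norm $1$, we get (ii).
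\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By \ref{unitroot} there are ordinary places different from $x$ and $x'$. By Theorem \ref{thmC}, the two completions are defined by essential norms of types $\alpha_x$ and $\alpha'_{x'}$. So (i) implies (iii) by Theorem \ref{thmB}. Clearly (iii) implies (ii). Finally (ii) implies (i) by \ref{type} and the functoriality of $\Ord_N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corsocle}]
A nonzero closed subrepresentation has a nonzero ordinary part, by \ref{normformula}. This ordinary part is the whole line $\alpha_x$. By naturality the subrepresentation contains the image of $\iota$, which is nonzero by \ref{banach} (ii). The same argument applies modulo $\varpi$.
\end{proof}

\section{The Levi subgroup of a mod $p$ automorphic representation}\label{sec6}

In this section $G$ is any split connected reductive group over $K$, and $k$ is algebraically closed of characteristic $p$. For a set $J$ of simple roots, $P_J=M_JU_J$ denotes the corresponding standard parabolic subgroup.

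\subsection{Recollections on the classification}
We use the classification of \cite{Ab13,AHHV17}, with $\overline B$ as the minimal parabolic subgroup. Together with \cite[Th.~1.1, Cor.~4.13]{AHV19} it gives the following.

\begin{thm}\label{classif}
Let $\sigma$ be an irreducible admissible $k$-representation of $G(K_x)$, with supersingular support on $M_I$. There is a set of simple roots $J\supset I$ with the following properties.
\begin{enumerate}[{\normalfont(i)}]
\item We have $\Ord_{U_{J'}}\sigma\neq0$ if and only if $J'\supset J$.
\item The set $I$ is a union of connected components of $J$. The representation $\Ord_{U_J}\sigma$ restricts to a supersingular representation of $M_I$, and the root subgroups of the components in $J\setminus I$ act trivially on it.
\end{enumerate}
Moreover, a supersingular representation has zero coinvariants under the unipotent radical of any proper parabolic subgroup.
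\end{thm}

We call $(I,J)$ the \emph{shape} of $\sigma$.

\subsection{Independence of the place}
Call a representation of an abstract group \emph{unipotent} if each of its nonzero subquotients has a nonzero invariant vector. This class is stable under subrepresentations, extensions and increasing unions. A unipotent representation $\cM$ has an exhaustive well-ordered filtration with trivial graded pieces. So if $O$ has zero coinvariants, then so does $\cM\otimes O$.

\begin{lem}\label{unipotent}
Let $S=\{x,v\}$ and $K_S=K_x\times K_v$. Let $H\subset G(\bbA^S)$ be a compact open subgroup and set $\Gamma_U=U(K)\cap H$. Then $C^\infty(U(K_S)/\Gamma_U,k)$ is a unipotent representation of $N(K)\cap H$, acting by conjugation.
\end{lem}

\begin{proof}
Filtering by the height of roots gives subgroups $1=Z_0\subset\cdots\subset Z_s=U$ with $[N,Z_{i+1}]\subset Z_i$. Let $\cM_i=C^\infty(Z_i(K_S)\backslash U(K_S)/\Gamma_U,k)$, so that $\cM_s=k$. We argue by descending induction on $i$.

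The group $Z_{i+1}(K_S)$ acts on $\cM_i$ through its quotient $C$ by $Z_i(K_S)(\Gamma_U\cap Z_{i+1})$, which is an abelian pro-$p$ group. This action commutes with conjugation by $N(K)\cap H$, and $\cM_i^C=\cM_{i+1}$ is unipotent. Choose open subgroups $C=C_0\supset C_1\supset\cdots$ with trivial intersection and successive indices $p$. Let $c$ generate $C_m/C_{m+1}$. The kernels of the powers of $c-1$ form a finite filtration of $\cM_i^{C_{m+1}}$, whose graded pieces embed in $\cM_i^{C_m}$. Hence every $\cM_i^{C_m}$ is unipotent, and so is their union $\cM_i$.
\end{proof}

\begin{thm}\label{shapes}
Under the hypothesis of Theorem \ref{thmD}, the representations $\sigma_x$ and $\sigma_v$ have the same shape.
\end{thm}

\begin{proof}
Let $S=\{x,v\}$, and let $(I_x,J_x)$ and $(I_v,J_v)$ be the two shapes. Any nonzero pure tensor generates $\sigma_x\otimes\sigma_v$. So its image in $\cA_G$ is nonzero, and the whole image is fixed by one compact open subgroup $H_0\subset G(\bbA^S)$.

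Evaluation at $g\in G(\bbA^S)$ gives a bilinear form $\langle\,,\rangle_g$ on $\sigma_x\times\sigma_v$. It is invariant under $G(K)\cap H$, where $H=gH_0g^{-1}$. By weak approximation,
\begin{equation}\label{nondeg}
\text{for all nonzero $\xi\in\sigma_x$ and $\phi\in\sigma_v$, there is $g$ with }\langle\xi,\phi\rangle_g\neq0.
\end{equation}

Suppose that $\Ord_U\sigma_v\neq0$. Then $\sigma_v$ contains $C_c^\infty(U(K_v),k)$ by \ref{theta} (i). So $\Ord_U\sigma_x\neq0$ by \ref{transfer} and (\ref{nondeg}). By symmetry and \ref{classif} (i), we get $J_x=J_v=:J$.

Now let $U=U_J$ and $O=O_x\otimes O_v$, where $O_y=\Ord_U\sigma_y$. Suppose that some connected component of $J$ lies in $I_x$ but not in $I_v$. Let $N'\subset M_J$ be generated by the positive root subgroups of this component. By \ref{classif}, the group $N'(K_v)$ acts trivially on $O_v$, whereas $O_x$ has zero $N'(K_x)$-coinvariants.

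Fix $g$. By strong approximation, $\Gamma'=N'(K)\cap H$ is dense in $N'(K_x)$, so $O_{\Gamma'}=0$. The $\Gamma_U$-coinvariants of the subspace $C_c^\infty(U(K_S),O)\subset\sigma_x\otimes\sigma_v$ are
$$C^\infty(U(K_S)/\Gamma_U,k)\otimes O.$$
By \ref{unipotent}, this representation has zero $\Gamma'$-coinvariants. Hence $\langle\,,\rangle_g$ vanishes on $C_c^\infty(U(K_x),O_x)\times C_c^\infty(U(K_v),O_v)$. This holds for every $g$, contrary to (\ref{nondeg}). Thus $I_x\subset I_v$, and equality follows by symmetry.
\end{proof}

\end{document}
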